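\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\numberwithin{equation}{section}

\def\rr{\mathbb{R}}
\def\hh{\mathbb{H}}
\def\p{\partial}
\def\n{\nabla}
\def\ep{\epsilon}
\def\<{\langle}
\def\>{\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Constant Gauss--Bonnet curvature]{Closed hypersurfaces of constant Gauss--Bonnet curvature in hyperbolic space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a closed connected hypersurface of $\hh^{n+1}$ whose $k$-th Gauss--Bonnet curvature is constant, $2\le k\le n/2$, is a geodesic sphere. This was known for embedded hypersurfaces under additional convexity assumptions. We assume no convexity, and the hypersurface need only be immersed. The conclusion extends to quotients of Gauss--Bonnet curvatures and to a larger class of linear Weingarten equations.
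\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A classical theorem of Alexandrov \cite{Al} says that geodesic spheres are the only closed embedded hypersurfaces of constant mean curvature in Euclidean or hyperbolic space. Reilly \cite{Re} reproved the Euclidean case by integral identities. The theorem was then extended to the higher order mean curvatures by Ros \cite{Ro}, Korevaar \cite{Ko} and Montiel--Ros \cite{MR}. For the mean curvature itself embeddedness is essential, as the tori of Wente \cite{We} in $\rr^3$ and of Bobenko \cite{Bo} in $\hh^3$ show.

In Euclidean space the mean curvatures of even order are intrinsic. Up to constant factors they are the Gauss--Bonnet, or Lovelock, curvatures \cite{Lo}
$$L_k=\frac1{2^k}\,\delta^{i_1\cdots i_{2k}}_{j_1\cdots j_{2k}}\,R_{i_1i_2}{}^{j_1j_2}\cdots R_{i_{2k-1}i_{2k}}{}^{j_{2k-1}j_{2k}}$$
of the induced metric. Here $L_0=1$, $L_1$ is the scalar curvature, and in dimension $2k$ the function $L_k$ is a multiple of the Gauss--Bonnet--Chern integrand.

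In hyperbolic space the two families differ. Let $F:\Sigma^n\to\hh^{n+1}$ be a smooth immersion with unit normal $\nu$. We denote by $\kappa_1,\dots,\kappa_n$ the eigenvalues of $h(v,w)=\<\n_v\nu,w\>$, and by $H_j$ their $j$-th elementary symmetric function divided by $\binom nj$. For a real polynomial of degree at most $n$ we write
$$[p]=\sum_j c_jH_j\qquad\text{if}\quad p(t)=\sum_j c_jt^j .$$
By the Gauss equation,
\begin{equation}\label{Lk}
L_k=\frac{n!}{(n-2k)!}\,[(t^2-1)^k]=\frac{n!}{(n-2k)!}\sum_{j=0}^k(-1)^j\binom kj H_{2k-2j}.
\end{equation}
These curvatures are central in the hyperbolic Alexandrov--Fenchel inequalities of Ge--Wang--Wu \cite{GWW}.

For $k\ge2$ the equation $L_k={\rm const}$ involves several mean curvatures with alternating signs, and the results above do not cover it. Wu--Xia \cite{WX} proved that a closed solution is a geodesic sphere if it is horospherically convex, that is, if all $\kappa_i\ge1$. Sheng--Wang--Wu \cite{SWW} weakened this to a cone condition on the shifted curvatures $\kappa_i-1$. To our knowledge, the question whether such an assumption is needed has remained open, even for embedded hypersurfaces. Our main result is that neither convexity nor embeddedness is needed.

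\begin{theorem}\label{thm1}
Let $2\le k\le n/2$, and let $F:\Sigma^n\to\hh^{n+1}$ be an immersion of a closed connected manifold. Assume that $L_k$ is constant, or that
\begin{equation}\label{rel0}
L_k=\sum_{j=0}^{k-1}c_jL_j\qquad\text{with constants }c_j\ge0 .
\end{equation}
Then $F$ is an embedding onto a geodesic sphere.
\end{theorem}

The hypothesis is intrinsic. Thus a closed connected Riemannian $n$-manifold with constant $L_k$ has no isometric immersion into $\hh^{n+1}$ unless it is a round sphere.

Theorem \ref{thm1} is a special case of a result on linear Weingarten equations. Let $2\le d\le n$ and fix numbers
\begin{equation}\label{ys}
y_1,\dots,y_d\in[-1,1],\qquad y_1+y_2\ge0,\qquad b:=y_d=\max_i y_i .
\end{equation}
Put $g_0=1$ and $g_i(t)=(t-y_1)\cdots(t-y_i)$.

\begin{theorem}\label{thm2}
Let $F:\Sigma^n\to\hh^{n+1}$ be a two-sided immersion of a closed connected manifold, with $\nu$ chosen so that all $\kappa_i>1$ at some point. Assume that
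\begin{equation}\label{rel}
[g_d]=\sum_{i=0}^{d-1}a_i[g_i]\quad\text{on }\Sigma,\qquad\text{with constants }a_i\ge0 .
\end{equation}
Then $F$ is an embedding onto a geodesic sphere.
\end{theorem}

Such a choice of $\nu$ is always possible: take the outward normal at a point of $\Sigma$ farthest from a fixed origin. The Gauss--Bonnet curvatures correspond to $y_i=(-1)^i$. The choice $y_i=0$ gives the mean curvatures $H_d$. The choice $y_i=1$ gives the shifted mean curvatures, whose constancy on embedded hypersurfaces was treated by Hu--Wei--Zhou \cite{HWZ}. The proof is the same for every $d\ge2$, although our interest is in the equations of higher degree. The tori mentioned above show that $d=1$ must be excluded.

The proof is by integration with a positive weight. Inequalities of Newton type first show that \eqref{rel} itself forces all the positivity that we need. The Minkowski formulas of a conformal Killing field then give the reverse of a weighted Heintze--Karcher inequality. This last step follows the pattern of \cite{Ro,MR,Br,HWZ}, and it requires a domain bounded by $\Sigma$. The next result supplies one.

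\begin{theorem}\label{thm3}
Let $n\ge2$, and let $F:\Sigma^n\to\hh^{n+1}$ be a closed immersed hypersurface with unit normal $\nu$. Assume that the sum of any $n-1$ principal curvatures is positive at every point. Then $\Sigma$ is the boundary of a compact $(n+1)$-manifold $M$, and $F$ extends to an immersion $M\to\hh^{n+1}$ for which $\nu$ is the outward normal.
\end{theorem}

We build $M$ by sweeping $\Sigma$ with hyperplanes and excluding collisions of the boundary inside each slice. This scheme is Gromov's \cite{Gr}, who used it for Euclidean hypersurfaces on which more than half of the principal curvatures are positive. That mean convexity prevents such collisions is also a familiar principle. The hypothesis of Theorem \ref{thm3} allows as many as $n-2$ negative principal curvatures, and we give a complete proof.

The plan of the paper is as follows. In Section 2 we derive the pointwise consequences of \eqref{rel} and recall the Minkowski formulas. Section 3 contains the proof of Theorem \ref{thm3}. In Section 4 we establish a weighted integral identity and prove Theorems \ref{thm2} and \ref{thm1}.

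\section{Newton inequalities and Minkowski formulas}

The first proposition is Newton's inequality when $g=t^m$. It comes from Laguerre's classical theorem on polar derivatives; see \cite{Ren} for inequalities of this kind. We include the short argument.

\begin{prop}\label{newton}
Let $\kappa\in\rr^n$, and let $g$ be a monic polynomial of degree $m\le n-2$ with only real zeros. Then
$$[tg]^2\ge[g]\,[t^2g].$$
\end{prop}

\begin{proof}
Call a real polynomial real-rooted if it vanishes identically or has no non-real zero. By Rolle's theorem, differentiation preserves this property. Set
$$Q_g(s)=[(t-s)^{n-m}g(t)].$$
We show by induction on $m$ that $Q_g$ is real-rooted. First, $Q_1(s)=\prod_i(\kappa_i-s)$. If $Q_g$ is real-rooted and $y\in\rr$, then so is the polynomial
$$w\mapsto w^{n-m}Q_g(y+1/w)=\big[(w(t-y)-1)^{n-m}g\big].$$
Its derivative is $(n-m)\,w^{n-m-1}Q_{(t-y)g}(y+1/w)$. Hence $Q_{(t-y)g}$ is real-rooted, which completes the induction.

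Differentiating $Q_g$ a total of $n-m-2$ times, we see that $[t^2g]-2s[tg]+s^2[g]$ is real-rooted. Its discriminant is therefore nonnegative.
\end{proof}

For the next two propositions we assume the hypotheses of Theorem \ref{thm2}. Wherever $[g_i]\ne0$, put
$$\rho_i=\frac{[tg_i]}{[g_i]},\qquad 0\le i\le d-1 .$$
Thus $\rho_0=H_1$ and
\begin{equation}\label{step}
[g_{i+1}]=(\rho_i-y_{i+1})\,[g_i].
\end{equation}

\begin{prop}\label{pos}
The $a_i$ are not all zero, and everywhere on $\Sigma$ we have $[g_i]>0$ for $0\le i\le d$ and
\begin{equation}\label{chain}
H_1=\rho_0\ge\rho_1\ge\dots\ge\rho_{d-1}>b .
\end{equation}
Moreover, the sum of any $n-1$ principal curvatures is positive.
\end{prop}

\begin{proof}
Let $U\subset\Sigma$ be the open set where all $[g_i]$ are positive. Since $y_j\le1$, each $g_i$ is a nontrivial combination of powers of $t-1$ with nonnegative coefficients. Also $[(t-1)^j]=H_j(\kappa_1-1,\dots,\kappa_n-1)$. Hence $U$ contains the point where all $\kappa_i>1$. Evaluating \eqref{rel} there shows that $a_l>0$ for some $l$.

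On $U$, Proposition \ref{newton} gives
\begin{equation}\label{diff}
\rho_i-\rho_{i+1}=\frac{[tg_i]^2-[g_i][t^2g_i]}{[g_i][g_{i+1}]}\ge0,\qquad 0\le i\le d-2,
\end{equation}
and \eqref{step} gives $\rho_{d-1}>b$. So \eqref{chain} holds on $U$.

In particular, each factor $\rho_i-y_{i+1}$ lies between $\rho_{d-1}-b$ and $C:=1+\max_\Sigma|H_1|$. By \eqref{rel} and \eqref{step},
$$a_l\le\frac{[g_d]}{[g_l]}\le C^d(\rho_{d-1}-b)\qquad\text{on }U.$$
It follows that $[g_i]\ge(a_lC^{-d})^i$ on $U$. Thus $U$ is closed, and $U=\Sigma$.

For the last assertion let $m=(y_1+y_2)/2\in[0,b]$ and $\mu_i=\kappa_i-m$. Then
$$H_1(\mu)=H_1-m>0,\qquad H_2(\mu)=[(t-m)^2]=[g_2]+\tfrac14(y_1-y_2)^2>0 .$$
Hence $\sum_j\mu_j>(\sum_j\mu_j^2)^{1/2}\ge\mu_i$ for each $i$, and so $\sum_{j\ne i}\kappa_j\ge\sum_{j\ne i}\mu_j>0$.
\end{proof}

The function
$$\psi(t)=\sum_{i=0}^{d-1}a_i\,\frac{g_i(t)}{g_d(t)}$$
decreases strictly from $+\infty$ to $0$ on $(b,\infty)$. Let $\lambda>b\ge0$ be the number with $\psi(\lambda)=1$. It will turn out to be the principal curvature of the sphere.

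\begin{prop}\label{between}
We have $\rho_{d-1}\le\lambda\le H_1$ on $\Sigma$.
\end{prop}

\begin{proof}
By \eqref{step}, equation \eqref{rel} reads
$$\sum_{i=0}^{d-1}a_i\prod_{j=i+1}^{d}\frac1{\rho_{j-1}-y_j}=1 .$$
With \eqref{chain} this gives $\psi(\rho_0)\le1\le\psi(\rho_{d-1})$.
\end{proof}

We close this section with the weight and the conformal Killing field. Fix $o\in\hh^{n+1}$ and let $V=\cosh{\rm dist}(o,\cdot)$. Then $\n^2V=V\bar g$, where $\bar g$ is the hyperbolic metric, so $\n V$ is conformal Killing. On $\Sigma$ put $u=\<\n V,\nu\>$. Since $|\n V|<V$,
\begin{equation}\label{weight}
V-yu>0\qquad\text{for every }y\in[-1,1].
\end{equation}
The Minkowski formulas (see \cite{MR}) state that
$$\int_\Sigma VH_{j-1}\,dA=\int_\Sigma uH_j\,dA,\qquad 1\le j\le n .$$
They hold on every closed two-sided immersed hypersurface. Indeed, they follow by contracting $\n^2_\Sigma V=V\bar g|_\Sigma-uh$ with the divergence-free Newton tensors. By linearity, for $y\in\rr$ and every polynomial $r$ of degree at most $n-1$,
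\begin{equation}\label{mink}
\int_\Sigma(V-yu)\,[r]\,dA=\int_\Sigma u\,[(t-y)r]\,dA .
\end{equation}

\section{Filling an immersed hypersurface}

Throughout this section $F$ is as in Theorem \ref{thm3}. We use the Klein model, in which $\hh^{n+1}$ is the unit ball of $\rr^{n+1}$ and affine hyperplanes are totally geodesic. Let $z$ be the last coordinate. We call $\tau\in\rr$ \emph{regular} if it is a regular value of $z\circ F$. By Sard's theorem such values are dense.

Let $E(x,s)=\exp_{F(x)}(s\nu(x))$ and $\sigma(x,s)=s$. Fix $\ep>0$ so small that $E$ is an immersion of $\Sigma\times[-\ep,0]$ and that, in the metric $E^*\bar g$,
\begin{equation}\label{trace}
\n^2\sigma\ \text{ has positive trace on every $(n-1)$-plane in }\ker d\sigma .
\end{equation}
This is possible because the restriction of $\n^2\sigma$ to $\ker d\sigma$ equals $h$ along $\sigma=0$. Put $N=\Sigma\times(-\ep,0]$ and identify $\Sigma$ with $\p N$. For $J\subset\rr$ write
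$$P_J=\{z\in J\}\subset\rr^{n+1},\qquad N_J=N\cap E^{-1}(P_J),\qquad \Sigma_J=\Sigma\cap N_J .$$

Let $J$ be a regular value, or a compact interval with regular endpoints. A \emph{filling over $J$} is a compact Hausdorff space $M\supset\Sigma_J$, possibly empty, with a continuous map $G:M\to P_J$ such that:
\begin{itemize}
\item[(a)] $G$ is a local homeomorphism from $M\setminus\Sigma_J$ to $P_J$;
\item[(b)] each $x\in\Sigma_J$ has open neighborhoods in $N_J$ and in $M$ that are homeomorphic by a map which fixes the points of $\Sigma_J$ and carries $E$ to $G$.
\end{itemize}
A filling over an interval restricts to a filling over each endpoint. Two fillings over adjacent intervals, with the same restriction to the common endpoint, glue to a filling over the union.

If $J=\{\tau\}$, a filling is a compact $n$-manifold with boundary $\Sigma_\tau$, immersed in $P_\tau$. The set $N_\tau$ is also an $n$-manifold with boundary $\Sigma_\tau$, immersed in $P_\tau$ by $E$.

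The curvature assumption enters only through the following local statement.

\begin{prop}\label{local}
Let $\tau$ be regular, and let $q,q'$ be interior points of $N_\tau$.
\begin{itemize}
\item[(i)] The point $q$ has arbitrarily small open neighborhoods $W$ in $N_\tau$ such that $W\cap\{\sigma>\sigma(q)\}$ is nonempty and connected.
\item[(ii)] If $E(q)=E(q')$, then for all neighborhoods $W$ of $q$ and $W'$ of $q'$ in $N_\tau$,
$$E\big(W\cap\{\sigma>\sigma(q)\}\big)\cap E\big(W'\cap\{\sigma>\sigma(q')\}\big)\ne\emptyset .$$
\end{itemize}
\end{prop}

\begin{proof}
Since $N_\tau$ is totally geodesic, the Hessian of $\sigma|_{N_\tau}$ is the restriction of $\n^2\sigma$. So \eqref{trace} has two consequences. At a regular point of $\sigma|_{N_\tau}$, the Hessian has positive trace on the tangent space of the level set. At a critical point, the sum of any $n-1$ of its eigenvalues is positive. In the latter case it has positive trace and at least two positive eigenvalues.

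(i) This is clear at a regular point. At a critical point take coordinates $(\xi,\eta)\in\rr^2\times\rr^{n-2}$ centered at $q$ in which the Hessian is positive definite on $\rr^2$. Near $q$ the function $\sigma$ is strictly convex in $\xi$. For small $r$, and then for small $r'$, we have $\sigma>\sigma(q)$ on the connected set
$$W_0=\{r/2<|\xi|<r,\ |\eta|<r'\}.$$
Let $W=\{|\xi|<r,\ |\eta|<r'\}$. By convexity, each point of $W$ can be joined to $W_0$ by a segment on which $\eta$ is constant and $\sigma$ is nondecreasing. This proves (i).

(ii) Transplant $\sigma-\sigma(q)$ near $q$ and $\sigma-\sigma(q')$ near $q'$ by $E$. We get functions $\sigma_1,\sigma_2$ near $w=E(q)$ in $P_\tau$, both vanishing at $w$. Suppose that near $w$ they are nowhere both positive. Let $Q_1,Q_2$ be their hyperbolic Hessians at $w$. There are three cases.

Assume first that both differentials at $w$ are nonzero. Then $d\sigma_2=-c\,d\sigma_1$ at $w$ for some $c>0$, and $\sigma_2\le0$ on the hypersurface $\{\sigma_1=0\}$. The function $\sigma_2+c\sigma_1$ is critical at $w$ and nonpositive on this hypersurface. Hence $Q_2+cQ_1\le0$ on $\ker d\sigma_1$. But both forms have positive trace there.

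Assume next that exactly one differential vanishes, say $d\sigma_1$. The set $\{v:Q_1(v,v)>0\}$ is open, nonempty and symmetric. So it contains a vector $v$ with $d\sigma_2(v)>0$. Both functions become positive in the direction $v$, a contradiction.

Assume finally that both differentials vanish. Let $e_1,\dots,e_n$ be an orthonormal eigenbasis of $Q_1$. Each vector $v=\sum\pm e_i$ has $Q_1(v,v)=\tr Q_1>0$. The average of $Q_2(v,v)$ over these vectors is $\tr Q_2>0$. So for one of them both functions become positive in the direction $v$, again a contradiction.
\end{proof}

Next we show that every filling of a slice contains a collar of the fixed width $\ep$.

\begin{prop}\label{collar}
Let $(D,G)$ be a filling over a regular value $\tau$. Then there is an open embedding $\iota:N_\tau\to D$ which is the identity on $\Sigma_\tau$ and satisfies $G\circ\iota=E$.
\end{prop}

\begin{proof}
For $0<a\le\ep$ let $N(a)=N_\tau\cap\{\sigma>-a\}$. By a \emph{collar of width $a$} we mean an open embedding of $N(a)$ with the two stated properties. Give $N_\tau$ and $D$ the flat metrics pulled back from $P_\tau$. Their normal exponential maps along $\Sigma_\tau$ then identify neighborhoods of the boundary. So a collar exists for small $a$.

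The function $\sigma$ attains its maximum on each component of $N(a)$. By Proposition \ref{local}(i) this cannot happen at an interior point. So every component meets $\Sigma_\tau$. As $G$ is locally injective, a collar of given width is therefore unique. Consequently there is a collar $\iota$ of maximal width $a$.

Suppose that $a<\ep$. The set $K=N_\tau\cap\{\sigma\ge-a\}$ is compact, and $N(a)$ is dense in it by Proposition \ref{local}(i).

\emph{Step 1: $\iota$ extends continuously to $K$.} Let $q\in K$ with $\sigma(q)=-a$. Since $D$ is compact, there are $q_j\in N(a)$ with $q_j\to q$ and $\iota(q_j)\to p\in D$. By injectivity, $\iota(q_j)$ eventually lies outside the open neighborhood $\iota(N(a/2))$ of $\p D$. Hence $p$ is an interior point. So $G$ maps a neighborhood $O$ of $p$ homeomorphically onto a neighborhood of $E(q)$.

Choose $W$ as in Proposition \ref{local}(i) with $E(W)\subset G(O)$. The lifts $\iota$ and $(G|_O)^{-1}\circ E$ agree at $q_j$ for large $j$. Hence they agree on the connected set $W\cap N(a)$. This gives the continuous extension, and the new points are mapped into the interior of $D$.

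\emph{Step 2: the extension is injective.} Suppose that $\iota(q)=\iota(q')$ with $q\ne q'$ in $K$. Then $q$ and $q'$ are interior points of $N_\tau$, and $E(q)=E(q')$. By Proposition \ref{local}(ii) there are distinct points $q_1,q_2\in N(a)$, arbitrarily close to $q$ and $q'$ respectively, with $E(q_1)=E(q_2)$. Since $G$ is injective near $\iota(q)$, we get $\iota(q_1)=\iota(q_2)$. This contradicts the injectivity of $\iota$ on $N(a)$.

\emph{Step 3: $\iota$ extends beyond $K$.} For $q\in K$ with $\sigma(q)=-a$ and for $|v|<r$, set $\iota(\exp_qv)=\exp_{\iota(q)}v$. Here we use the flat metrics and identify tangent spaces by $E$ and $G$. Since $\iota$ is uniformly continuous on $K$, for small $r$ these maps agree with each other and with $\iota$ on overlaps. We obtain a local homeomorphism near $K$ which is injective on the compact set $K$. It is therefore injective on a neighborhood of $K$. This neighborhood contains $N(a')$ for some $a'>a$, contrary to the maximality of $a$.
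\end{proof}

Let $Z$ be the vector field on $\Sigma\times[-\ep,0]$ with $dE(Z)=\p_z$. Fix $\delta>0$ with $\delta\max|Z\sigma|<\ep/8$.

\begin{prop}\label{extend}
Let $\tau<\tau'\le\tau+\delta$ be regular. Then every filling $(D,G)$ over $\tau$ is the restriction of a filling over $J=[\tau,\tau']$.
\end{prop}

\begin{proof}
Let $\iota$ be the embedding from Proposition \ref{collar}, and put
$$A=N_\tau\cap\{-\tfrac34\ep<\sigma<-\tfrac14\ep\},\qquad D_0=D\setminus\iota\big(N_\tau\cap\{\sigma>-\tfrac34\ep\}\big).$$
The set $D_0$ is compact, and $D_0\cup\iota(A)$ is an open subset of the interior of $D$.

For $q\in A$ and $s\in J$, let $\Psi(q,s)$ be the point reached from $q$ by the flow of $Z$ after time $s-\tau$. Along such a flow line $\sigma$ changes by less than $\ep/8$. Hence $\Psi:A\times J\to N_J$ is a well defined open embedding. Flowing backwards, we see that its image contains $S=N_J\cap\{\sigma=-\ep/2\}$. Define
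\begin{align*}
M_1&=N_J\cap\{\sigma\ge-\ep/2\},\\
M_2&=(D_0\times J)\cup\{(\iota(q),s):\ q\in A,\ s\in J,\ \sigma(\Psi(q,s))\le-\ep/2\}.
\end{align*}
The inequality in the second line holds whenever $\sigma(q)\le-5\ep/8$, and fails whenever $\sigma(q)\ge-3\ep/8$. So $M_2$ is a compact subset of $D\times J$, and $\Psi$ identifies its frontier in $D\times J$ with $S$.

Glue $M_1$ and $M_2$ along $S$. Map $M_1$ to $P_J$ by $E$, and map $M_2$ by $(p,s)\mapsto G(p)+(s-\tau)\p_z$. Near $S$, the map $\Psi$ identifies the glued space with an open subset of $N_J$, and the glued map with $E$. Thus (a) holds along $S$. At all other points (a) and (b) are immediate. The restriction of this filling to $\tau$ is identified with $D$ by $\iota$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{thm3}.}
Choose regular values $\tau_0<\dots<\tau_m$ with gaps at most $\delta$, such that $\tau_0<z\circ F<\tau_m$. Start with the empty filling over $\tau_0$. Applying Proposition \ref{extend} repeatedly and gluing, we get a filling $(M,G)$ over $[\tau_0,\tau_m]$.

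The restriction of $M$ to $\tau_m$ has compact and open image in the hyperplane $P_{\tau_m}$, so it is empty. By (a) and (b), $M$ is then a compact manifold with boundary $\Sigma$. In the smooth structure pulled back by $G$, the map $G$ is an immersion into $\rr^{n+1}$ which extends $F$, and $\nu$ points outward. A nonconstant linear function has no interior maximum on $M$. Hence $G(M)$ lies in the convex hull of $F(\Sigma)$, and so in the Klein ball. \qed

\section{Rigidity}

The next identity is a form of Brendle's weighted Heintze--Karcher inequality \cite{Br}. We derive it by the weighted Reilly argument of Qiu--Xia \cite{QX}, which makes it clear that $M$ need not be embedded.

\begin{prop}\label{HK}
Let $M^{n+1}$ be a compact manifold with boundary $\Sigma$, immersed in $\hh^{n+1}$, with outward normal $\nu$. Let $f$ be the solution of
\begin{equation*}
\begin{cases}
\Delta f-(n+1)f=n+1&\text{in }M,\\
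f=0&\text{on }\Sigma,
\end{cases}
\end{equation*}
and put $B=\n^2f-(f+1)\bar g$. Then for every $\lambda>0$,
\begin{multline}\label{id}
\frac1n\int_MV|B|^2\,dx+\int_\Sigma V(H_1-\lambda)f_\nu^2\,dA+\frac1\lambda\int_\Sigma V(1-\lambda f_\nu)^2\,dA\\
=\frac1\lambda\int_\Sigma(V-\lambda u)\,dA .
\end{multline}
In particular, if $H_1\ge\lambda$ and $\int_\Sigma(V-\lambda u)\,dA\le0$, then $\Sigma$ is totally umbilical.
\end{prop}

\begin{proof}
We pull back $\bar g$ and $V$ to $M$. The Dirichlet problem is coercive, so $f$ exists and is smooth. The tensor $B$ is trace-free. Since ${\rm Ric}=-n\bar g$,
$$\dv B=d\Delta f-n\,df-df=0 .$$
Let $Y=V\n f-f\n V$. The symmetric part of $\n Y$ is $V(B+\bar g)$. Therefore
$$\dv Y=(n+1)V=\Delta V,\qquad \dv\big(B(Y)\big)=V|B|^2 .$$
On $\Sigma$ we have $Y=Vf_\nu\nu$, and the tangential part of $B$ is $f_\nu h-\bar g|_\Sigma$. As $B$ is trace-free, $B(\nu,\nu)=n(1-H_1f_\nu)$. The divergence theorem gives
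$$\int_\Sigma Vf_\nu\,dA=\int_\Sigma u\,dA,\qquad \frac1n\int_MV|B|^2\,dx=\int_\Sigma V(f_\nu-H_1f_\nu^2)\,dA .$$
Inserting these into the left side of \eqref{id} and expanding the square proves the identity.

Under the last hypotheses, the three terms on the left of \eqref{id} are nonnegative and must vanish. So $B=0$ and $f_\nu=1/\lambda$, which gives $h=\lambda\bar g|_\Sigma$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{thm2}.}
We have $g_i=(t-b)g_{i-1}+(b-y_i)g_{i-1}$ with $b-y_i\ge0$. By induction, $(g_i-g_i(b))/(t-b)$ is a combination of $g_0,\dots,g_{i-1}$ with nonnegative coefficients. Hence
\begin{equation}\label{divide}
g_d-\sum_{i=0}^{d-1}a_ig_i=(t-b)\,r-\alpha,\qquad r=g_{d-1}-\sum_{j=0}^{d-2}\beta_jg_j,
\end{equation}
with constants $\beta_j\ge0$ and $\alpha=\sum_ia_ig_i(b)\ge0$. Equation \eqref{rel} says that $[(t-b)r]=\alpha$. Since $[(t-b)g_j]=(\rho_j-b)[g_j]$, this can be written as
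\begin{equation}\label{key}
(\rho_{d-1}-b)\,[r]=\alpha+\sum_{j=0}^{d-2}\beta_j(\rho_j-\rho_{d-1})[g_j].
\end{equation}
By Propositions \ref{pos} and \ref{between}, it follows that
\begin{equation}\label{lower}
[r]\ge\frac{\alpha}{\lambda-b}\qquad\text{on }\Sigma .
\end{equation}
On the other hand, \eqref{mink} gives
\begin{equation}\label{int}
\int_\Sigma(V-bu)\,[r]\,dA=\alpha\int_\Sigma u\,dA ,
\end{equation}
and the weight $V-bu$ is positive by \eqref{weight}.

\emph{Case 1: $\alpha>0$.} From \eqref{lower} and \eqref{int} we get $\int_\Sigma(V-bu)\,dA\le(\lambda-b)\int_\Sigma u\,dA$, that is,
$$\int_\Sigma(V-\lambda u)\,dA\le0 .$$
By Proposition \ref{pos} and Theorem \ref{thm3}, $\Sigma$ bounds a compact immersed manifold with outward normal $\nu$. Since $H_1\ge\lambda$, Proposition \ref{HK} shows that $\Sigma$ is totally umbilical.

\emph{Case 2: $\alpha=0$.} Now \eqref{lower} and \eqref{int} give $[r]\equiv0$. As $[g_{d-1}]>0$, some $\beta_j$ is positive. Let $l$ be the least such index. By \eqref{key} and \eqref{chain}, the numbers $\rho_l,\dots,\rho_{d-1}$ have a common value $\rho>b$ at each point. By \eqref{step},
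$$0=\frac{[r]}{[g_l]}=\frac{r(\rho)}{g_l(\rho)} .$$
Then \eqref{divide} gives $\psi(\rho)=1$. Hence $\rho_{d-1}\equiv\lambda$.

Suppose that $\rho_i\equiv\lambda$ for some $1\le i\le d-1$. Apply \eqref{mink} to the polynomial $(t-\lambda)g_{i-1}$ with $y=y_i$. This gives
$$\int_\Sigma(V-y_iu)(\rho_{i-1}-\lambda)[g_{i-1}]\,dA=\int_\Sigma u\,(\rho_i-\lambda)[g_i]\,dA=0 .$$
The integrand on the left is nonnegative, so $\rho_{i-1}\equiv\lambda$. By descending induction, $\rho_0=\rho_1$. In view of \eqref{diff} this means $H_1^2=H_2$, and again $\Sigma$ is totally umbilical.

In both cases $F$ is a local isometry from the closed manifold $\Sigma$ to a complete connected umbilical hypersurface, and so it is a covering map. That hypersurface is then compact, hence a geodesic sphere. Since $n\ge2$ the sphere is simply connected, and $F$ is an embedding. \qed

\medskip

\noindent{\bf Proof of Theorem \ref{thm1}.}
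Assume first that $F$ is two-sided, and choose $\nu$ so that all $\kappa_i>1$ at some point. Take $d=2k$ and $y_i=(-1)^i$. Then \eqref{ys} holds and $g_{2j}=(t^2-1)^j$. By \eqref{Lk}, $L_j$ is a positive multiple of $[g_{2j}]$.

At the chosen point $[g_{2k}]>0$, because $g_{2k}=(t-1)^k\big((t-1)+2\big)^k$. So if $L_k$ is constant, the constant is positive, and this is a case of \eqref{rel0}. Relation \eqref{rel0} has the form \eqref{rel}, and Theorem \ref{thm2} applies.

If $F$ were one-sided, we could apply this to the connected double cover of $\Sigma$ formed by the unit normals. The induced immersion of the cover would then be injective, which is impossible. \qed

\end{document}
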